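\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Tb}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
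\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Arm}{Arm}

\title{M\"obius covariant fields from three-dimensional\\ Brownian loop soups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Lc^\theta$ be a Brownian loop soup in $\R^3$, at any intensity $\theta$ for which some spherical shell has a positive probability of not being crossed by a cluster. This includes all $\theta\le 1/2$. We prove that every cluster has a nondegenerate Minkowski content of dimension $3-\xi$, where $\xi\in(0,1)$ is the one-arm exponent. Summing these measures with independent signs gives a random distribution $h_\theta$ that is covariant under all M\"obius maps. For $\theta\le1/2$ this field is not Gaussian.

The one-arm probability was previously known up to multiplicative constants. We show that it equals $c_\theta R^{-\xi}(1+O(R^{-\delta}))$. We also show that the probability that one cluster visits $n$ small balls, once renormalised, converges to a M\"obius covariant function of their centres. For $n=2,3$ the limit has the form that Polyakov predicted for critical systems.

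The proofs carry to three dimensions the method of Jego, Lupu and Qian for planar loop soups, which is based on a Markov chain of clusters conditioned to survive. Their surrounding loops have no analogue in space. We replace them by scales at which the whole connection passes through a single loop.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Brownian loop soup of Lawler and Werner \cite{LW04} is a Poisson collection of Brownian loops, governed by an intensity $\theta>0$. Loops that intersect form clusters, and in the plane these are now well understood.
\begin{itemize}[leftmargin=*]
\item For $\theta\le1/2$, the outer boundaries of the outermost clusters form a conformal loop ensemble \cite{SW12}.
\item For $\theta=1/2$, each cluster has a Minkowski content, and the sum of these measures with independent signs is the Gaussian free field (GFF) \cite{ALS20,ALS23}. This is the continuum form of Lupu's metric graph coupling \cite{Lup16}.
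\item For $\theta<1/2$ there is no GFF to rely on. Jego, Lupu and Qian \cite{JLQ23} showed that the Minkowski contents still exist, and that their signed sum is a new conformally invariant field.
\end{itemize}

Three is the only higher dimension in which Brownian loops intersect. Werner \cite{Wer21} conjectured that the picture at $\theta=1/2$ persists there: the Brownian clusters should be the scaling limits of the metric graph clusters, and should produce the GFF in the same way. Cai and Ding \cite{CD25,CD26} showed that the Brownian clusters are in fact strictly smaller. The GFF is therefore of no direct help in describing them, at any intensity.

A direct study was started by Jego and Lupu \cite{JL26}, who proved the conformal invariance of the soup, the existence of a phase transition and the existence of a one-arm exponent. Gao \cite{Gao26} then proved that one-arm probabilities are quasi-multiplicative, related the exponent to the dimension of the clusters, and showed that several critical intensities coincide. These results determine connection probabilities up to multiplicative constants, which is not enough to define a measure on a cluster. They leave the following question open.
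\begin{center}
\emph{Do three-dimensional Brownian clusters carry natural measures,\\ and do these measures add up to a conformally covariant field?}
\end{center}
We answer both parts positively, at every intensity for which crossing probabilities are not identically one.

\paragraph{The planar method}
We follow the strategy of \cite{JLQ23}. The authors explore the soup around a point, scale after scale, and view the result as a Markov chain of clusters conditioned to survive. They show that this chain keeps returning to favourable configurations, from which it has a chance of forgetting its initial condition. Ratios of connection probabilities then converge, although the probabilities themselves are never computed. A second moment argument turns this into the existence of Minkowski contents.

\paragraph{What changes in three dimensions}
In the plane, the chain forgets its past when some loops surround the origin, since these merge all crossing clusters. No loop does this in space. We use the opposite event: one loop catches the explored cluster and crosses a shell that no cluster of the other loops crosses. Beyond the shell only the outer part of this loop matters, and we can couple that part with a Brownian path of fixed law.

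Two facts make this event frequent under the conditioning. First, the one-arm probability is comparable to an expected Newtonian capacity, so that passing through a single loop costs a bounded factor. Second, clusters are better than single loops at making long crossings, so that long loops stay rare. Together they give an exponential tail for the coupling time, and this is why our gauge is an exact power.

\subsection{A M\"obius covariant field built from the clusters}

Let $p_t$ be the heat kernel of $\R^3$ and $\P^{z,z}_t$ the law of a Brownian bridge of duration $t$ from $z$ to $z$. The loop soup $\Lc=\Lc^\theta$ is a Poisson point process with intensity $\theta\mu$, where
\[
\mu=\int_{\R^3}\int_0^\infty \P^{z,z}_t\,p_t(z,z)\,\frac{\dd t}{t}\,\dd z .
\]

\begin{notation}
A \emph{chain} is a finite sequence of loops in which consecutive loops intersect. A \emph{cluster} is the union of a maximal family of loops any two of which are joined by a chain. We write $A\leftrightarrow T$ if $A\cap T\ne\varnothing$ or if some chain of $\Lc$ meets both $A$ and $T$. We denote by $B(x,r)$, $B^\circ(x,r)$ and $S(x,r)$ the closed ball, the open ball and the sphere, and omit $x$ when it is the origin. Finally,
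\[
\pi(R):=\P\big(B(1)\leftrightarrow S(R)\big)\quad\text{for }R>1,\qquad \pi(R):=1\quad\text{for }R\le1 .
\]
\end{notation}

The following assumption is in force throughout the paper.

\begin{assumption}\label{A:main}
There exists $R_0\ge2$ such that $\pi(R_0)<1$.
\end{assumption}

The one-arm exponent is $\xi=\xi(\theta):=-\lim_{R\to\infty}\log\pi(R)/\log R$. We will recover along the way that it exists and lies in $(0,1)$. Cai and Ding proved that $\xi(1/2)>1/2$; see \cite{CD25} and \cite[Proposition 10.2]{CD26}. By monotonicity,
\begin{equation}\label{E:CD}
\text{for all }\theta\le1/2,\quad\text{Assumption \ref{A:main} holds and }\xi(\theta)>1/2 .
\end{equation}

Let $(\Cc_k)_{k\ge1}$ be a measurable enumeration of the clusters. For a cluster $\Cc$ and $r>0$, set
\[
m_{\Cc,r}(\dd x):=r^{-\xi}\,\one_{\{B(x,r)\cap\Cc\neq\varnothing\}}\,\dd x .
\]
For a M\"obius map $\phi$ of $\R^3\cup\{\infty\}$, we write $|\phi'(x)|$ for its dilation factor at $x$.

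\begin{theorem}[Minkowski contents]\label{T:minkowski}
For every $k\ge1$, the measure $m_{\Cc_k,r}$ converges in probability as $r\to0$, for the weak topology, to a finite measure $m_{\Cc_k}$. Almost surely, this measure has no atoms and its support is the closure of $\Cc_k$. Moreover, for every M\"obius map $\phi$, almost surely,
\begin{equation}\label{E:cov_measure}
m_{\phi(\Cc_k)}=\phi_*\big(|\phi'|^{3-\xi}\,m_{\Cc_k}\big).
\end{equation}
\end{theorem}

Let $(\sigma_k)_{k\ge1}$ be independent uniform signs, independent of $\Lc$.

\begin{theorem}[Construction and properties of $h_\theta$]\label{T:field}
For every $s>\xi$, the series $h_\theta:=\sum_{k}\sigma_k m_{\Cc_k}$ converges in $H^{-s}_{\mathrm{loc}}(\R^3)$, almost surely and in $L^2$. The limit has the following properties.
\begin{enumerate}
\item Covariance: there exists $c_\theta\in(0,\infty)$ such that for all test functions $f,g$,
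\[
\E[(h_\theta,f)(h_\theta,g)]=c_\theta\iint\frac{f(x)g(y)}{|x-y|^{2\xi}}\,\dd x\,\dd y .
\]
\item M\"obius covariance: for every M\"obius map $\phi$, the fields $|\phi'|^{\xi}\,h_\theta\circ\phi$ and $h_\theta$ have the same law on $\R^3\setminus\{\phi^{-1}(\infty)\}$.
\item Moments: if $f\ge0$ is a nonzero test function, then $\|(h_\theta,f)\|_{L^p}\ge c(f)\,p^{\xi}$ for all $p\ge2$, with $c(f)>0$. In particular $h_\theta$ is not Gaussian when $\xi>1/2$, which by \eqref{E:CD} covers all $\theta\le1/2$.
\end{enumerate}
\end{theorem}

\subsection{Connecting several points with a cluster}

The two theorems above rest on exact asymptotics for connection probabilities. We begin with one point.

\begin{theorem}[Sharp one-arm asymptotics]\label{T:one_point}
There exist $\delta,C>0$ such that the following holds. For every nonempty closed set $T$ and every $x\notin T$ there is a number $G(x,T)\ge0$ such that, with $d=\dist(x,T)$,
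\[
\big|\P(B(x,r)\leftrightarrow T)-G(x,T)\,r^{\xi}\big|\le C\,(r/d)^{\xi+\delta},\qquad 0<r<d .
\]
If $T$ has positive Newtonian capacity then $G(x,T)>0$. In particular,
\begin{equation}\label{E:sharp}
\pi(R)=c_\theta R^{-\xi}\big(1+O(R^{-\delta})\big)\qquad\text{for some }c_\theta\in(0,\infty).
\end{equation}
\end{theorem}

\begin{theorem}[Connectivity functions]\label{T:n_point}
For all $n\ge2$ and all distinct $x_1,\dots,x_n\in\R^3$, the limit
\[
\tau_n(x_1,\dots,x_n):=\lim_{r_1,\dots,r_n\to0}\ \prod_{i=1}^n r_i^{-\xi}\ \P\big(\text{some cluster meets every }B(x_i,r_i)\big)
\]
exists in $(0,\infty)$. For every M\"obius map $\phi$ that is finite at these points,
\begin{equation}\label{E:cov_tau}
\tau_n(\phi(x_1),\dots,\phi(x_n))=\tau_n(x_1,\dots,x_n)\prod_{i=1}^n|\phi'(x_i)|^{-\xi}.
\end{equation}
In particular, for some $c'_\theta\in(0,\infty)$,
\[
\tau_2(x,y)=\frac{c_\theta}{|x-y|^{2\xi}},\qquad
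\tau_3(x,y,z)=\frac{c_\theta'}{|x-y|^{\xi}\,|y-z|^{\xi}\,|z-x|^{\xi}} .
\]
\end{theorem}

The constant $c_\theta$ is the same in Theorems \ref{T:field}, \ref{T:one_point} and \ref{T:n_point}. The covariance of the field is thus the two-point connectivity of the soup.

\begin{remark}
We do not compute $\xi$. We also do not decide whether Assumption \ref{A:main} holds at the critical intensity; if it does, all four theorems apply there. We use \eqref{E:CD} only to describe the range of intensities covered by the statements.
\end{remark}

\subsection{Relation to other constructions}

Polyakov \cite{Pol70} derived the above form of the three-point function from the hypothesis that critical systems are conformally invariant. For planar critical percolation, the covariance of connectivity functions was proved by Camia \cite{Cam24}. Signed sums of cluster measures go back to Camia and Newman \cite{CN09}.

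Forgetting of initial conditions under a singular conditioning appears in Kesten's construction of the incipient infinite cluster \cite{Kes86}. Garban, Pete and Schramm \cite{GPS13} combined it with a second moment argument to build measures on planar clusters. In three dimensions, related arguments treat non-intersecting Brownian paths and cut points \cite{LV12,HLLS22}.

Besides the scheme of \cite{JLQ23}, we borrow three ideas. Coupling a chain with a fixed regeneration law is the splitting technique of Athreya and Ney \cite{AN78} and Nummelin \cite{Num78}. Deducing sharp asymptotics from a renewal equation with a mass gap is the method of Ornstein--Zernike theory \cite{CI02}. Measuring a loop cluster by its expected capacity comes from Chang and Sapozhnikov \cite{CS16}.

\subsection{Organisation of the paper}

\begin{itemize}[leftmargin=*]
\item Section \ref{S:prelim}: we collect estimates on the loop measure and compare $\pi$ with an expected capacity.
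\item Section \ref{S:coupling}: we construct the coupling and prove Theorem \ref{T:one_point}, in the stronger form of Theorem \ref{T:target}.
\item Section \ref{S:points}: we prove Theorem \ref{T:n_point}.
\item Section \ref{S:minkowski}: we construct the Minkowski contents and prove Theorem \ref{T:minkowski}.
\item Section \ref{S:field}: we construct $h_\theta$ and prove Theorem \ref{T:field}.
\end{itemize}

\section{Preliminaries}\label{S:prelim}

Constants $c,C\in(0,\infty)$ may depend on $\theta$ and may change from line to line.

\subsection{Poisson processes and Brownian motion}

We use the FKG inequality for Poisson processes and the Mecke formula
\[
\E\sum_{\ell\in\Lc}F(\ell,\Lc\setminus\{\ell\})=\theta\int\E[F(\ell,\Lc)]\,\mu(\dd\ell),
\]
together with its multivariate version; see \cite{LP17}. We also use the BK inequality \cite{vdB96}: the probability that increasing events are witnessed by disjoint finite families of loops is at most the product of their probabilities. By \cite{JL26}, for every M\"obius map $\phi$, the traces of the loops of $\phi(\Lc)$ have the same law as those of $\Lc$.

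Let $\cp$ denote Newtonian capacity, normalised by $\cp(B(r))=r$, and let $\iota(z)=z/|z|^2$. We need three classical facts about Brownian motion in $\R^3$; see \cite{MP10} for background.
\begin{enumerate}[label=(B\arabic*),leftmargin=*]
\item\label{B1} From $z$, it hits a Borel set $K$ with probability at most $\cp(K)/\dist(z,K)$. If $V$ is a compact subset of a domain $\Omega$, $z\in V$ and $K\subset V$, then it hits $K$ before leaving $\Omega$ with probability at least $c(\Omega,V)\cp(K)$.
\item\label{B2} Almost surely, each of its nontrivial arcs has positive capacity.
\item\label{B3} If it starts outside $B(a)$, is conditioned to hit $S(a)$ and is stopped there, then its image under $\iota$ is a time-changed Brownian motion stopped on $S(1/a)$.
\end{enumerate}

\subsection{Loops crossing a shell}

Let $\lambda_a$ be the uniform probability measure on $S(a)$. We disintegrate the law of Brownian motion started at $x\in S(a)$ and stopped on $S(2a)$ according to its endpoint, as $\int\mathsf P^{\rm in}_{x,y}\,\lambda_{2a}(\dd y)$. Likewise, we write $\int\mathsf P^{\rm out}_{y,x}\,\lambda_a(\dd x)$ for the law of Brownian motion started at $y\in S(2a)$ and stopped on $S(a)$, restricted to the event that it hits $S(a)$. This event has probability $1/2$. The total masses of $\mathsf P^{\rm in}_{x,y}$ and $\mathsf P^{\rm out}_{y,x}$ are Poisson kernels, and lie between two absolute positive constants.

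A loop that meets $S(a)$ and $S(2a)$ makes some number $k\ge1$ of round trips between the two spheres, and splits into $k$ \emph{inner pieces} and $k$ \emph{outer pieces}. We use the standard decomposition of the loop measure along these crossings (see \cite{LW04,LJ11}, and \cite{JL26} for rerooting in $\R^d$). As a measure on unrooted loops, the restriction of $\mu$ to loops with $k$ round trips is the image under concatenation of
\begin{equation}\label{E:decomp}
\frac1k\int\bigotimes_{i=1}^k\big(\mathsf P^{\rm in}_{x_i,y_i}\otimes\mathsf P^{\rm out}_{y_i,x_{i+1}}\big)\prod_{i=1}^k\lambda_a(\dd x_i)\lambda_{2a}(\dd y_i),\qquad x_{k+1}=x_1 .
\end{equation}
This measure has mass at most $C2^{-k}$.

Let $\mathbf P_a=2\iint\mathsf P^{\rm out}_{y,x}\,\lambda_a(\dd x)\lambda_{2a}(\dd y)$. This is the law of a Brownian path $\gamma$ started from $\lambda_{2a}$, conditioned to hit $S(a)$ and stopped there. By the Markov property, \ref{B1} and \ref{B3},
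\begin{equation}\label{E:gamma}
\mathbf P_a(\gamma\text{ meets }S(R))\le\frac{2a}{R},\qquad
\mathbf P_a(\gamma\text{ meets }K')\ge c\,a\cp(\iota K')\quad\text{for }K'\subset\{|z|\ge4a\}.
\end{equation}

\begin{lemma}\label{L:upper}
If $K\subset B(a/2)$, then $\mu(\ell\text{ meets }K\text{ and }S(2a))\le C\cp(K)/a$. Consequently,
\begin{align}
\mu(\ell\text{ meets }B(r)\text{ and }S(R))&\le Cr/R &&\text{for }R\ge4r,\label{E:one_loop}\\
\mu(\ell\text{ meets }K,\ \diam\ell>\eta R)&\le C(\eta)\cp(K)/R &&\text{for }K\subset B(R),\ \eta\in(0,1).\label{E:cap_upper}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{E:decomp}, one of the $k$ inner pieces has to meet $K$. By cyclic symmetry we may assume that it is the first, at the price of a factor $k$. Bound the mass of the last outer piece by $C$ and integrate out the other pieces. By \ref{B1}, the $k$-th term is at most $C2^{-k}\cp(K)/a$. This proves the first bound and \eqref{E:one_loop}. For \eqref{E:cap_upper}, cover $K$ by balls of radius $\eta R/8$.
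\end{proof}

The next lemma says that a loop which catches a set $K$ can forget $K$ on its way out.

\begin{lemma}\label{L:minor}
Let $K\subset B(a/2)$, and restrict $\mu$ to the loops that make exactly one round trip and meet $K$. The distribution of the outer piece then has a density with respect to $\mathbf P_a$, which is at least $c\cp(K)/a$.

If moreover $K\cap B^\circ(1)=\varnothing$ and the loops are also required to avoid $B(1/2)$, then the density, denoted by $p(K,\gamma)$, is at least $c(a)\cp(K)$.
\end{lemma}

\begin{proof}
By \eqref{E:decomp}, the density at a path from $y$ to $x$ is $\frac12\mathsf P^{\rm in}_{x,y}(\text{meets }K)$. Apply the strong Markov property at the hitting time of $K$, then \ref{B1} and the lower bound on the Poisson kernel of $B(2a)$. For the second claim, do the same in $B^\circ(2a)\setminus B(1/2)$.
\end{proof}

Lemma \ref{L:minor} and \eqref{E:gamma} give a gluing estimate: for $K\subset B(a/2)$ and $K'\subset\{|z|\ge4a\}$,
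\begin{equation}\label{E:glue}
\P(\text{some loop of }\Lc\text{ meets }K\text{ and }K')\ge c\cp(K)\cp(\iota K').
\end{equation}
Here we used that $\cp(K)\cp(\iota K')\le1$.

\begin{lemma}\label{L:large}
Let $B(x_i,4d_i)$, $1\le i\le n$, be disjoint balls. Call a loop \emph{large} if, for some $i$, it meets $B(x_i,d_i)$ and $S(x_i,2d_i)$. Let $D_i$ be the minimum of $d_i$ and the distance from $x_i$ to the large loops of $\Lc$. Then for all $\beta\in(0,1)$,
\[
\E\prod_{i=1}^n(d_i/D_i)^\beta\le C(n,\beta).
\]
\end{lemma}

\begin{proof}
Fix $\beta'\in(\beta,1)$, a nonempty set $I$ of indices and numbers $\eps_i\le1/2$. We first bound the measure of the large loops that meet $B(x_i,\eps_id_i)$ for all $i\in I$. Pick $i_0\in I$ and apply \eqref{E:decomp} around $x_{i_0}$, with $a=d_{i_0}$. By the strong Markov property, Brownian motion started on $S(x_{i_0},a)$ visits all these balls with probability at most $v:=n!\prod_{i\in I}\eps_i$.

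In the $k$-th term, stop the path at the first time during its last outer piece at which all the balls have been visited. It is then at distance at least $2a$ from $x_{i_0}$, so that its hitting density on $S(x_{i_0},a)$ is at most $C$. The $k$-th term is therefore at most $C\min(v,2^{1-k})$, and the sum over $k$ is at most $Cv^{\beta'}$.

We now sum over the ways of sharing the balls between different loops. The multivariate Mecke formula gives $\P(D_i\le\eps_id_i\text{ for all }i\in I)\le C\prod_{i\in I}\eps_i^{\beta'}$. Since $\beta'>\beta$, the lemma follows by integration.
\end{proof}

\subsection{First estimates on the one-arm probability}

\begin{lemma}\label{L:small}
Almost surely, there exists $\eta>0$ such that no chain of loops of diameter at most $\eta$ joins $B(1)$ to $S(R_0)$. Moreover, $\pi(R)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The event that such a chain exists for every $\eta$ has probability $0$ or $1$ by Kolmogorov's law, and its probability is at most $\pi(R_0)<1$.

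Next, group the loops according to the integer part of $\log_{R_0}\max_{z\in\ell}|z|$. The groups are i.i.d.\ up to scaling, so dilation by $R_0$ acts on $\Lc$ as a Bernoulli shift. By the ergodic theorem, almost surely one of the shells $\{R_0^k\le|z|\le R_0^{k+1}\}$, $k\ge0$, is not crossed.
\end{proof}

In particular, clusters are bounded, and a fixed point almost surely lies in the closure of no cluster.

For $R\ge1$, let $K_R$ be the union of $B(1)$ and of the chains that start from $B(1)$ and are contained in $B^\circ(R)$. Set $\chi(R):=\E\cp(K_R)$. This function is nondecreasing and at least $1$. For $b\le R$, let $O_{b,R}$ be the union of $\{|z|\ge R\}$ and of the chains that start from this set and avoid $B(b)$. By inversion and scaling,
\begin{equation}\label{E:outer}
\E\cp(\iota O_{b,R})=\chi(R/b)/R .
\end{equation}
The next statement is in the range of the results of \cite{JL26,Gao26}. We include a short proof because we need the comparison with $\chi$.

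\begin{proposition}\label{P:apriori}
For all $R\ge1$, we have $c\chi(R)/R\le\pi(R)\le C\chi(R)/R$. The exponent $\xi$ exists and belongs to $[0,1)$, and there is $C_0\ge1$ such that
\begin{equation}\label{E:upper_pi}
\pi(R)\le C_0R^{-\xi}\qquad\text{for all }R>0 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: upper bound.} Let $R\ge2R_0$ and $\eta<1/(2R_0)$. On $\{B(1)\leftrightarrow S(R)\}$, consider a shortest connecting chain. All its loops except the last are contained in $B^\circ(R)$.

Suppose that one of its loops $\ell$ has diameter larger than $\eta R$. Then $\ell$ meets the set $K_R$ built from $\Lc\setminus\{\ell\}$. By the Mecke formula and \eqref{E:cap_upper}, this has probability at most $C(\eta)\chi(R)/R$.

Otherwise, loops of diameter at most $\eta R$ join $B(1)$ to $S(R/(2R_0))$ and also join $B(R/R_0)$ to $S(R)$. These two events involve disjoint sets of loops, so they are independent. By Lemma \ref{L:small} and scaling, we can fix $\eta$ so that the second has probability at most $1/(4R_0)$. Hence
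\[
R\pi(R)\le C\chi(R)+\frac12\cdot\frac{R}{2R_0}\,\pi\Big(\frac R{2R_0}\Big).
\]
Iterating gives $R\pi(R)\le C\chi(R)$.

\textbf{Step 2: supermultiplicativity.} Let $R,R'\ge1$. The set $K_R$, the set $O_{8R,8RR'}$ and the loops that meet both $B(R)$ and $S(8R)$ are independent. By \eqref{E:glue} with $a=2R$ and by \eqref{E:outer},
\[
\pi(RR')\ge\pi(8RR')\ge c\,\frac{\chi(R)\chi(R')}{RR'} .
\]
Taking $R'=1$ gives the lower bound on $\pi$. Using Step 1, we also get $\pi(RR')\ge c\pi(R)\pi(R')$. Fekete's lemma yields the existence of $\xi$ and \eqref{E:upper_pi}.

\textbf{Step 3: $\xi<1$.} By Lemma \ref{L:minor} with $K=B(1)$, by \ref{B2} and by scaling, the loops that meet $B(1)$ and have capacity at least $ca$ have measure at least $c/a$, for all $a\ge2$. The largest capacity of a loop meeting $B(1)$ thus has infinite mean, and $\chi(R)\to\infty$. Hence $R\pi(R)\to\infty$, and \eqref{E:upper_pi} forces $\xi<1$.
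\end{proof}

\section{Coupling of conditioned clusters: proof of Theorem \ref{T:one_point}}\label{S:coupling}

In Section \ref{S:points} we will condition on part of the soup, so we need more general targets than closed sets. A \emph{target} is a triple $\Tb=(T,\Mc,\Omega)$ consisting of a closed set $T$, a countable family $\Mc$ of loops and an open set $\Omega\supset B^\circ(1)$. We require that $T$ and the loops of $\Mc$ lie in $\{|z|\ge1\}$. For a set $A$ and a family $\Nc$ of loops, we write
\[
A\xrightarrow{\ \Nc\ }\Tb\qquad\text{if $A\subset\Omega$, and $A\leftrightarrow T$ using the loops of }\Mc\cup\{\ell\in\Nc:\ell\subset\Omega\}.
\]
Dilations act on all three components. The basic example is $\Tb^\circ:=(\{|z|\ge1\},\varnothing,\R^3)$. Note that $A\xrightarrow{\Nc}\Tb$ implies $A\xrightarrow{\Nc}\Tb^\circ$, for every target $\Tb$.

\begin{theorem}\label{T:target}
There exist $\delta,C>0$ such that for every target $\Tb$ there is $G(\Tb)\in[0,C]$ with
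\[
\Big|\P\big(B(r)\xrightarrow{\ \Lc\ }\Tb\big)-G(\Tb)\,r^\xi\Big|\le Cr^{\xi+\delta},\qquad 0<r<1 .
\]
Moreover, $G(\Tb^\circ)>0$.
\end{theorem}

Section \ref{SS:chain} defines the chain and shows that it forgets its past at regenerations. Section \ref{SS:tail} shows that, conditionally on survival, the first regeneration comes early. Section \ref{SS:renewal} deduces the theorem.

\subsection{The chain of clusters and its regenerations}\label{SS:chain}

Let $M\ge32R_0^2$ and $\eps>0$ be parameters, which will be fixed in this order in Section \ref{SS:tail}. Set
\[
R_1=4R_0,\qquad a=MR_1,\qquad b=2R_0a,\qquad \Lambda=4b=32R_0^2M\le M^2 .
\]
For each scale $j\ge0$, we split the space of loops into three classes:
\begin{itemize}[leftmargin=*]
\item the outer loops $\mathsf O_j$, which avoid $B(R_1\Lambda^j)$;
\item the bridging loops $\mathsf B_j$, which meet $B(R_1\Lambda^j)$ and $S(a\Lambda^j)$ but avoid $B(\Lambda^j/2)$;
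\item the inner loops $\mathsf I_j$, which are all the others.
\end{itemize}
Every loop that meets $B(\Lambda^j/2)$ belongs to $\mathsf I_j$, and $\mu(\mathsf B_j)=\mu(\mathsf B_0)<\infty$.

Let $N_j$ be the event that no chain of $\Lc\cap\mathsf O_j$ joins $B(2a\Lambda^j)$ to $S(b\Lambda^j)$. It depends only on loops that meet $B(b\Lambda^j)$, and $\P(N_j)\ge1-\pi(R_0)>0$.

\paragraph{Initial conditions}
An initial condition consists of a source $A$, a family $\Lc'\subset\Lc$ and an event $E$. We use two kinds.
\begin{itemize}[leftmargin=*]
\item \emph{Ball start}: $A=B(s)$ with $s\in(\Lambda^{-1},1]$, $\Lc'=\Lc$, and $E$ is the sure event.
\item \emph{Regenerated start}: $A$ is a path $\gamma$ with law $\mathbf P_a$ independent of $\Lc$, $\Lc'=\Lc\cap\mathsf O_0$, and $E=N_0$.
\end{itemize}
Let $(U_j)_{j\ge1}$ be independent uniform variables on $[0,1]$, independent of everything else. For $j\ge1$, set
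\[
\Fc_j:=\sigma(A,\ \Lc\cap\mathsf I_j,\ U_1,\dots,U_{j-1}).
\]
This is a filtration. For both starts, $E\in\Fc_1$, and $\Lc'$ contains $\Lc\cap(\mathsf B_j\cup\mathsf O_j)$ for all $j\ge1$.

\paragraph{Favourable configurations}
Let $\Sigma_j=\{\Lambda^j\le|z|\le R_1\Lambda^j\}$. Let $X_j$ be the part of $\Sigma_j$ covered by the chains of $\Lc'\cap\mathsf I_j$ that start from $A$. We say that the scale $j\ge1$ is \emph{favourable}, and write $F_j\in\Fc_j$ for this event, if
\[
A\subset B(\Lambda^j/2),\qquad\text{no loop of }\Lc\cap\mathsf I_j\text{ meets }S(a\Lambda^j),\qquad\cp(X_j)\ge\eps\Lambda^j .
\]
By Lemma \ref{L:minor}, there is a constant $p_0>0$, depending on $a$ and $\eps$, such that $p(\Lambda^{-j}X_j,\cdot)\ge p_0$ on $F_j$.

\paragraph{Regenerations}
Let $\Rc_j$ be the event that $F_j$ and $N_j$ occur, and that the following three conditions hold:
\begin{itemize}[leftmargin=*]
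\item $\Lc\cap\mathsf B_j$ consists of a single loop $\ell_j$;
\item $\ell_j$ meets $X_j$ and makes exactly one round trip between $S(a\Lambda^j)$ and $S(2a\Lambda^j)$;
\item its outer piece $\gamma_j$ satisfies $U_j\le p_0/p(\Lambda^{-j}X_j,\Lambda^{-j}\gamma_j)$.
\end{itemize}
Since $b<\Lambda/2$, we have $\Rc_j\in\Fc_{j+1}$. The last condition couples $\gamma_j$ with a path whose law does not depend on the past.

For a target $\Tb$ and $n\ge1$, let
\[
u_n:=\P\Big(N_0,\ \gamma\xrightarrow{\ \Lc\cap\mathsf O_0\ }\Lambda^n\Tb\Big)
\]
be the connection probability for the regenerated start. We write $u_n^\circ$ when $\Tb=\Tb^\circ$.

\begin{proposition}[Coalescence]\label{P:coalescence}
Let $q:=\theta p_0e^{-\theta\mu(\mathsf B_0)}$. For both starts, every target $\Tb$ and all $1\le j<n$,
\[
\P\big(\Rc_j,\ A\xrightarrow{\ \Lc'\ }\Lambda^n\Tb\ \big|\ \Fc_j\big)=q\,\one_{F_j}\,u_{n-j}.
\]
\end{proposition}

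\begin{proof}
We first claim that on $\Rc_j$,
\begin{equation}\label{E:equiv}
A\xrightarrow{\ \Lc'\ }\Lambda^n\Tb\qquad\Longleftrightarrow\qquad\gamma_j\xrightarrow{\ \Lc\cap\mathsf O_j\ }\Lambda^n\Tb .
\end{equation}
Write $\Lambda^n\Tb=(T,\Mc,\Omega)$ and $B=B(2a\Lambda^j)\subset\Omega$. On $\Rc_j$, the ball $B$ contains $A$, all the loops of $\Lc\cap\mathsf I_j$, and the inner piece of $\ell_j$. In particular, $\ell_j\subset\Omega$ if and only if $\gamma_j\subset\Omega$. Since $\ell_j$ is joined to $A$ by loops of $\Lc'\cap\mathsf I_j$, the right side of \eqref{E:equiv} implies the left side.

Conversely, read a connecting chain starting from $T$, and let $\ell$ be its first loop that meets $B$. The earlier loops belong to $\Mc$ or to $\mathsf O_j$. The loop $\ell$ is not in $\Mc$. It is not in $\mathsf I_j$, because it meets its predecessor (or $T$) outside $B$. It is not in $\mathsf O_j$, because the part of the chain between the last loop of $\Mc$ (or $T$) and $\ell$ would then contradict $N_j$. So $\ell=\ell_j$. Its predecessor meets it outside $B$, hence on $\gamma_j$. This proves \eqref{E:equiv}.

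Now $\Lc\cap\mathsf B_j$, $U_j$, $\Lc\cap\mathsf O_j$ and $\Fc_j$ are independent. Work conditionally on $\Fc_j$, on the event $F_j$. By the definition of the density $p$, the three conditions on the bridging loop hold with $\Lambda^{-j}\gamma_j\in\dd\gamma$ with probability $\theta e^{-\theta\mu(\mathsf B_0)}p_0\,\mathbf P_a(\dd\gamma)$. The event $N_j$ and the right side of \eqref{E:equiv} depend only on $\gamma_j$ and $\Lc\cap\mathsf O_j$. Scale invariance concludes the proof.
\end{proof}

\subsection{Exponential tail of the coupling time}\label{SS:tail}

Define the first regeneration and the survival event by
\[
J:=\min\{j\ge1:\Rc_j\text{ occurs}\},\qquad \Sc_n:=E\cap\big\{A\xrightarrow{\ \Lc'\ }\Lambda^n\Tb^\circ\big\}.
\]

\begin{proposition}[Mass gap]\label{P:gap}
One can choose $M$ and $\eps$ so that, for some $\delta_1,C>0$, for both starts and all $n\ge1$,
\[
\P(\Sc_n,\ J\ge n)\le C\Lambda^{-(\xi+\delta_1)n},
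\]
and so that $\P(N_0\cap F_1)>0$ for the regenerated start.
\end{proposition}

We state three lemmas, deduce the proposition, and then prove the lemmas. The first says that an attempt at a favourable scale succeeds with a probability that stays positive under the conditioning.

\begin{lemma}\label{L:attempt}
For any $M$ and $\eps$, there are $c,C>0$ and $c_*\in(0,1)$ such that
\[
c\,\pi(\Lambda^n/b)\le u_n^\circ\le C\Lambda^{-\xi n}\qquad\text{for all }n\ge1,
\]
and $\P(\Rc_j\cap\Sc_n\mid\Fc_j)\ge c_*\one_{F_j}\P(\Sc_n\mid\Fc_j)$ for all $1\le j<n$.
\end{lemma}

The other two lemmas control the unfavourable scales. We say that the scale $j$ is \emph{jumped} if a loop of $\Lc$ meets $B(R_1\Lambda^j)$ and $S(a\Lambda^j)$. We say that it is \emph{thin} if $B(\Lambda^j)$ is joined to $S(R_1\Lambda^j)$ by a chain of $\Lc$ with two properties: each of its loops meets $\Sigma_j$ and lies in $B(a\Lambda^j)$, and its intersection with $\Sigma_j$ has capacity less than $\eps\Lambda^j$.

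\begin{lemma}\label{L:jumped}
If $M$ is large enough, then for all $m\ge1$,
\[
\P\big(B(1)\leftrightarrow S(\Lambda^m),\ \text{at least $m/3$ of the scales $0,\dots,m-1$ are jumped}\big)\le C_0\Lambda^{-(\xi+(1-\xi)/24)m}.
\]
\end{lemma}

\begin{lemma}\label{L:thin}
Fix $M$. The events $\{j\text{ is thin}\}$ are independent, and their common probability tends to $0$ as $\eps\to0$. If $\eps$ is small enough, then $\P(N_0\cap F_1)>0$ for the regenerated start.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:gap}]
Fix $M$ as in Lemma \ref{L:jumped}. Then fix $\eps$ so small that the last claim of Lemma \ref{L:thin} holds and $2\,\P(0\text{ is thin})^{1/3}\le\Lambda^{-1}$.

Condition on $A$, and let $j_0\ge1$ be the least integer such that $A\subset B(\Lambda^{j_0}/2)$. Suppose that $m:=n-j_0\ge1$. On $\Sc_n$ we have $B(\Lambda^{j_0})\leftrightarrow S(\Lambda^n)$.

On $\Sc_n$, a scale $j\in[j_0,n)$ that is neither jumped nor thin is favourable. Indeed, stop a chain from $A$ at its first loop that meets $S(R_1\Lambda^j)$. Since $j$ is not jumped, its loops belong to $\mathsf I_j$, and no loop of $\Lc\cap\mathsf I_j$ meets $S(a\Lambda^j)$. Now keep the part of this chain that begins with its last loop meeting $B(\Lambda^j)$. Since $j$ is not thin, this part shows that $\cp(X_j)\ge\eps\Lambda^j$.

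Among these $m$ scales, therefore, at least $m/3$ are jumped, or at least $m/3$ are thin, or at least $m/3$ are favourable. The first case is bounded by Lemma \ref{L:jumped} and scaling. The second has probability at most $2^m\P(0\text{ is thin})^{m/3}\le\Lambda^{-m}$. For the third, Lemma \ref{L:attempt} shows that
\[
\one_{\{J>j\}}\,(1-c_*)^{-\#\{1\le i\le j\,:\,F_i\text{ occurs}\}},\qquad 0\le j<n,
\]
is a supermartingale for $(\Fc_{j+1})$ under the law conditioned on $\Sc_n$. By \eqref{E:upper_pi}, the third case thus contributes at most $(1-c_*)^{m/3}C_0\Lambda^{-\xi m}$ to the probability of $\Sc_n\cap\{J\ge n\}$.

Altogether, for some $\delta_1\in(0,1-\xi)$,
\[
\P(\Sc_n,\ J\ge n\mid A)\le C\Lambda^{-(\xi+\delta_1)(n-j_0)} .
\]
This bound is trivial when $n\le j_0$. For the ball start, $j_0=1$. For the regenerated start, $\E\Lambda^{(\xi+\delta_1)j_0}<\infty$ by \eqref{E:gamma}, because $\xi+\delta_1<1$.
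\end{proof}

\begin{proof}[Proof of Lemma \ref{L:attempt}]
The upper bound on $u^\circ_n$ follows from \eqref{E:upper_pi}, since $\E\max_{z\in\gamma}|z|^\xi<\infty$ by \eqref{E:gamma}.

For the lower bound, note that $N_0$, $\gamma$ and $O_{b,\Lambda^n}$ are independent, and that $b\ge4a$. By \eqref{E:gamma}, \eqref{E:outer} and Proposition \ref{P:apriori},
\[
u_n^\circ\ge\P(N_0)\,\P(\gamma\text{ meets }O_{b,\Lambda^n})\ge c\,\Lambda^{-n}\chi(\Lambda^n/b)\ge c\,\pi(\Lambda^n/b).
\]
On $F_j$, the set $A$ and the loops of $\Lc\cap\mathsf I_j$ lie in $B^\circ(a\Lambda^j)$. Survival then requires the other loops, which are independent of $\Fc_j$, to join $B(b\Lambda^j)$ to $S(\Lambda^n)$. Hence $\P(\Sc_n\mid\Fc_j)\le\one_E\,\pi(\Lambda^{n-j}/b)$ on $F_j$. On the other hand, $\P(\Rc_j\cap\Sc_n\mid\Fc_j)=q\one_E\,u^\circ_{n-j}$ on $F_j$, by Proposition \ref{P:coalescence}. Comparing the two gives the last claim.
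\end{proof}

\begin{proof}[Proof of Lemma \ref{L:jumped}]
Let $t=m\log\Lambda$. To a loop $\ell$ we associate the interval $I(\ell)=\{\log|z|:z\in\ell\}$. Call $\ell$ \emph{long} if $|I(\ell)|\ge\log M$ and $I(\ell)$ meets $[0,t]$. Let $\mathsf n$ be the number of long loops in $\Lc$, and let $V$ be the length of the part of $[0,t]$ covered by their intervals.

Condition on the long loops. The uncovered part of $[0,t]$ consists of at most $\mathsf n+1$ gaps, at mutual distance at least $\log M$. On the event $\Cc:=\{B(1)\leftrightarrow S(e^t)\}$, the shell corresponding to any closed subinterval of a gap is crossed by loops with $|I(\ell)|<\log M$. Such a loop meets at most one gap, so the crossings of different gaps are independent. By \eqref{E:upper_pi},
\[
\P(\Cc\mid\text{long loops})\le C_0^{\mathsf n+1}e^{-\xi(t-V)} .
\]
Let $\beta=(1+\xi)/2$. Since $V$ is at most the sum of $|I(\ell)|$ over the long loops, the exponential formula for Poisson processes gives
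\[
\E\big[\one_\Cc\,e^{(\beta-\xi)V}\big]\le C_0e^{-\xi t}\exp\Big(\theta C_0\int_{\ell\text{ long}}e^{\beta|I(\ell)|}\,\mu(\dd\ell)\Big).
\]
Consider the loops with $|I(\ell)|\in[k,k+1)$, $k\ge3$, for which $\min I(\ell)$ lies in a given unit interval. By \eqref{E:one_loop} they have measure at most $Ce^{-k}$. The last integral is therefore at most
\[
C\sum_{k\ge\log M-1}(t+k+3)e^{-(1-\beta)k}\le\kappa(M)\,t,
\]
where $\kappa(M)\to0$ as $M\to\infty$ because $\beta<1$. We take $M$ so large that $\theta C_0\kappa(M)\le(\beta-\xi)/12$.

The jumped scales provide disjoint covered intervals of length $\log M\ge\frac12\log\Lambda$. If there are at least $m/3$ of them, then $V\ge t/6$. Markov's inequality bounds the probability in the lemma by $C_0e^{-\xi t-(\beta-\xi)t/12}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:thin}]
Since $a<\Lambda$, different scales involve disjoint sets of loops. This gives independence.

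By Lemma \ref{L:small}, there is almost surely some $\eta>0$ such that every chain from $B(1)$ to $S(R_1)$ contains a loop of diameter larger than $\eta$ meeting $\{2\le|z|\le2R_0\}$. There are finitely many such loops. Each has a nontrivial arc in $\Sigma_0$, whose capacity is positive by \ref{B2}. Hence $\P(0\text{ is thin})\to0$ as $\eps\to0$.

For the last claim, with positive probability $\gamma$ leaves $B(b)$ and stays in $B(2b)=B(\Lambda/2)$. Fix such a path, and consider the loops that meet $\gamma$, avoid $B(b)$, leave $B(\Lambda)$ and stay in $B(2\Lambda)$. By \ref{B1} and \ref{B2} they have positive measure. If $\Lc$ contains one of them, then $\cp(X_1)>0$.

The presence of such a loop is independent of the pair of events $N_0$ and $\{$no loop of $\Lc\cap\mathsf I_1$ meets $S(a\Lambda)\}$. These two events are decreasing and have positive probability, so by FKG their intersection has positive probability. It remains to take $\eps$ small.
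\end{proof}

\subsection{Convergence of the renormalised connection probabilities}\label{SS:renewal}

\begin{proof}[Proof of Theorem \ref{T:target}]
\textbf{Step 1: the renewal equation.} For either start, set $w_j:=q\,\P(E\cap F_j\cap\{J\ge j\})$. These numbers do not depend on the target. We decompose according to the value of $J$ and apply Proposition \ref{P:coalescence}, noting that $E\cap\{J\ge j\}\in\Fc_j$. This gives
\begin{equation}\label{E:renewal}
\P\big(E,\ A\xrightarrow{\ \Lc'\ }\Lambda^n\Tb\big)=\sum_{j=1}^{n-1}w_j\,u_{n-j}+z_n ,
\end{equation}
where $0\le z_n\le\P(\Sc_n,J\ge n)$. Since $E\cap F_j\subset\Sc_j$, Proposition \ref{P:gap} shows that $w_n$ and $z_n$ are at most $C\Lambda^{-(\xi+\delta_1)n}$, uniformly in the target and in the start.

\textbf{Step 2: the regenerated start.} Here the left side of \eqref{E:renewal} is $u_n$. Set $\hat u(\zeta)=\sum_{n\ge1}u_n\Lambda^{\xi n}\zeta^n$, and define $\hat w$ and $\hat z$ in the same way. The series $\hat w$ and $\hat z$ converge for $|\zeta|<\Lambda^{\delta_1}$. By Lemma \ref{L:attempt}, $\hat u$ converges for $|\zeta|<1$, and there
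\[
(1-\hat w)\,\hat u=\hat z .
\]
We claim that $\hat w(1)=1$. Take $\Tb=\Tb^\circ$. Then $z_1=u_1^\circ>0$, so $\hat w<1$ on $(0,1)$ and $\hat w(1)\le1$. If $\hat w(1)<1$, then $\hat u$ would have radius of convergence larger than $1$. This contradicts the bound $u_n^\circ\ge\Lambda^{-\xi n+o(n)}$ given by Lemma \ref{L:attempt}.

Proposition \ref{P:gap} gives $w_1>0$. Hence $\zeta=1$ is the only zero of $1-\hat w$ in the closed unit disc, and it is simple. Choose $\delta\in(0,\delta_1)$ such that there is no other zero in $\{|\zeta|\le\Lambda^{\delta}\}$. On this disc, $\hat z$ is bounded uniformly in $\Tb$. The residue theorem now gives, uniformly in $\Tb$,
\[
\Lambda^{\xi n}u_n=g(\Tb)+O(\Lambda^{-\delta n}),\qquad g(\Tb):=\hat z(1)/\hat w'(1)\in[0,C].
\]

\textbf{Step 3: the ball start.} For $A=B(s)$, let $v(s):=\sum_jw_j\Lambda^{\xi j}$. Extend $v$ from $(\Lambda^{-1},1]$ to $(0,\infty)$ by $v(\Lambda s)=\Lambda^\xi v(s)$. Insert Step 2 into \eqref{E:renewal} and rescale, with $r=s\Lambda^{-n}$. We obtain, uniformly in $\Tb$ and $r<1$,
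\begin{equation}\label{E:product}
\P\big(B(r)\xrightarrow{\ \Lc\ }\Tb\big)=v(r)\,g(\Tb)+O(r^{\xi+\delta}).
\end{equation}
For $\Tb=\Tb^\circ$ the left side is $\pi(1/r)=r^{\xi+o(1)}$. Replacing $r$ by $r\Lambda^{-n}$ and letting $n\to\infty$, we see that $g(\Tb^\circ)>0$ and that $v$ is positive and nondecreasing.

For $\lambda\ge1$, connecting $B(r)$ to $\lambda\Tb^\circ$ has the same probability as connecting $B(r/\lambda)$ to $\Tb^\circ$. The same limit gives $v(r)g(\lambda\Tb^\circ)=v(r/\lambda)g(\Tb^\circ)$. So $v(r/\lambda)/v(r)$ does not depend on $r$. A positive monotone function with this property is a multiple of a power, and therefore $v(r)=v(1)r^\xi$. The theorem follows from \eqref{E:product}, with $G(\Tb)=v(1)g(\Tb)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:one_point}]
After a translation and a dilation, the estimate is Theorem \ref{T:target} for the target $(T,\varnothing,\R^3)$. In particular \eqref{E:sharp} holds. Since $\pi(R)\to0$, we also get $\xi>0$.

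For positivity, we show that for all $t>0$,
\begin{equation}\label{E:G_lower}
G(x,T)\ge c\,t^{-1-\xi}\cp(T_t),\qquad T_t:=T\cap\{t\le|z-x|\le2t\}.
\end{equation}
Take $x=0$ and $r\le t/8$. Let $K$ be the union of $B(r)$ and of the chains from $B(r)$ contained in $B^\circ(t/8)$. By Proposition \ref{P:apriori} and \eqref{E:sharp}, $\E\cp(K)=r\chi(t/(8r))\ge ct(r/t)^\xi$. On the shell containing $T_t$, the map $\iota$ multiplies distances by a factor of order $t^{-2}$, so $\cp(\iota T_t)\ge ct^{-2}\cp(T_t)$. Now apply \eqref{E:glue} with $a=t/4$.
\end{proof}

\section{Connectivity functions: proof of Theorem \ref{T:n_point}}\label{S:points}

We state two intermediate results, use them to prove the theorem, and then prove them. Let $\Arm(x,r,d)$ be the event that $B(x,r)\leftrightarrow\{z:|z-x|\ge d\}$.

\begin{lemma}\label{L:arms}
If the balls $B(x_i,4d_i)$, $1\le i\le n$, are disjoint, then for all $r_1,\dots,r_n>0$,
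\[
\P\Big(\bigcap_{i=1}^n\Arm(x_i,r_i,d_i)\Big)\le C(n)\prod_{i=1}^n(r_i/d_i)^\xi .
\]
\end{lemma}

\begin{proposition}\label{P:limit}
Let $x_1,\dots,x_n$ be distinct points, and let $\Ec$ be one of the following events:
\begin{enumerate}[label=(\alph*)]
\item some cluster of $\Lc$ meets every $B(x_i,r_i)$, where $n\ge2$;
\item the cluster of $\Gamma$ in $\Lc\cup\{\Gamma\}$ meets every $B(x_i,r_i)$, where $\Gamma$ is a fixed loop avoiding the points $x_i$.
\end{enumerate}
Then $\prod_ir_i^{-\xi}\,\P(\Ec)$ has a finite limit as $r_1,\dots,r_n\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:n_point}]
The limit exists by Proposition \ref{P:limit}. To see that it is positive, fix $d$ such that the balls $B(x_i,4d)$ are disjoint. Let $K_i$ be the union of $B(x_i,r)$ and of the chains from it contained in $B^\circ(x_i,d/2)$. These sets are independent, and $\E\cp(K_i)\ge cr^\xi$. Apply Lemma \ref{L:minor} around $x_1$ with $a=d$, and ask the outer piece to visit $K_2,\dots,K_n$ in turn. By \ref{B1} and the strong Markov property, the loops that meet every $K_i$ have measure at least $c\prod_i\cp(K_i)$, where $c$ depends on the points. The cluster of such a loop meets all the balls. Hence $\tau_n>0$.

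For small $r$, the set $\phi(B(x_i,r))$ lies between two balls centred at $\phi(x_i)$ with radii $(1+o(1))|\phi'(x_i)|r$. So \eqref{E:cov_tau} follows from the M\"obius invariance of the soup.

For $n=2$, $x=0$ and $|y|=1$, the inversion $\iota$ shows that the connection probability lies between two values of the form $\pi((1+o(1))r^{-2})$. Thus $\tau_2(0,y)=c_\theta$, and similarities give the general formula. Finally, we have $|\phi(x)-\phi(y)|^2=|\phi'(x)||\phi'(y)||x-y|^2$. The function $\tau_3\prod_{i<j}|x_i-x_j|^\xi$ is therefore M\"obius invariant. It is constant because the M\"obius group acts transitively on triples of distinct points.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:arms}]
Condition on the large loops of Lemma \ref{L:large}. The other loops have to realise $\Arm(x_i,r_i,D_i/2)$ for each $i$. A loop that is not large meets at most one of the balls $B(x_i,d_i)$, so these events are conditionally independent. The probability is therefore at most $\E\prod_i\pi(D_i/(2r_i))$. We conclude with \eqref{E:upper_pi} and Lemma \ref{L:large} for $\beta=\xi$.
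\end{proof}

\begin{proof}[Proof of Proposition \ref{P:limit}]
Fix $d$ such that the balls $B(x_i,4d)$ are disjoint and, in case (b), avoid $\Gamma$. Let $\max_ir_i<\rho<d$, and write $\Arm_i=\Arm(x_i,r_i,d)$. Let $\Lc_i$ be the family of loops contained in $B^\circ(x_i,\rho)$. Let $\Mc$ consist of all the other loops, including $\Gamma$ in case (b). We say that a cluster of $\Mc$ \emph{crosses at $i$} if it meets $B(x_i,\rho)$ and $S(x_i,d)$. Consider two events that depend only on $\Mc$:
\begin{itemize}[leftmargin=*]
\item $\mathcal U$: for each $i$, at most one cluster of $\Mc$ crosses at $i$;
\item $\mathcal H$: some cluster of $\Mc$, containing $\Gamma$ in case (b), meets every $B(x_i,\rho)$.
\end{itemize}

\textbf{Step 1: factorisation.} We claim that
\begin{equation}\label{E:factor}
\Ec\cap\mathcal U=\mathcal H\cap\mathcal U\cap\bigcap_{i}\Arm_i .
\end{equation}
On $\Arm_i$, stop a chain from $B(x_i,r_i)$ when it first reaches $S(x_i,d)$. What follows its last loop in $\Lc_i$ is a chain of $\Mc$ that crosses at $i$. On $\mathcal H\cap\mathcal U$, this chain belongs to the cluster given by $\mathcal H$. This proves one inclusion.

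Conversely, $\Ec$ implies every $\Arm_i$. Take a chain from $B(x_1,r_1)$ to another ball $B(x_k,r_k)$ or to $\Gamma$, and delete its loops in $\bigcup_i\Lc_i$. Among the remaining pieces, keep those that run between two different balls $B(x_i,\rho)$, or from such a ball to $\Gamma$. Two consecutive pieces of this kind cross at a common index. On $\mathcal U$, they all belong to the unique cluster of $\Mc$ that crosses at $1$. Hence $\mathcal H$ occurs.

\textbf{Step 2: convergence on $\mathcal U$.} Given $\Mc$, the events $\Arm_i$ are independent, since $\Arm_i$ depends only on $\Mc$ and $\Lc_i$. Let $\rho_i$ be the minimum of $\rho$ and the distance from $x_i$ to the loops of $\Mc$. After a translation and a dilation by $1/\rho_i$, the triple
\[
\big(\{|z-x_i|\ge d\},\ \Mc,\ B^\circ(x_i,\rho)\big)
\]
is a target. By Theorem \ref{T:target}, $r_i^{-\xi}\P(\Arm_i\mid\Mc)$ converges as $r_i\to0$, and it is bounded by $C\rho_i^{-\xi}$. Lemma \ref{L:large}, applied with $d_i=\rho/2$, shows that $\prod_i\rho_i^{-\xi}$ is integrable. By \eqref{E:factor} and dominated convergence, $\prod_ir_i^{-\xi}\,\P(\Ec\cap\mathcal U)$ converges for each fixed $\rho$.

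\textbf{Step 3: the complement of $\mathcal U$.} We now use the large loops and the distances $D_i$ of Lemma \ref{L:large} with $d_i=d$. Suppose that $\Ec$ occurs, that two clusters of $\Mc$ cross at $k$, and that $\rho<D_k/2$. Consider the loops of $\Mc$ that meet $B(x_k,D_k/2)$. At least two of their clusters join $B(x_k,\rho)$ to $S(x_k,D_k/2)$.

Follow a chain from $B(x_k,r_k)$ towards $S(x_k,D_k/2)$ until it first uses a loop of one of these clusters, and then continue inside that cluster. Together with a second cluster, this gives disjoint witnesses for $\Arm(x_k,r_k,D_k/2)$ and $\Arm(x_k,\rho,D_k/2)$. Neither witness uses a large loop.

Condition on the large loops as in Lemma \ref{L:arms}, and apply the BK inequality near $x_k$. Recalling that $\pi=1$ on $(0,1]$, we get
\[
\prod_ir_i^{-\xi}\ \P(\Ec\setminus\mathcal U)\le C\sum_{k=1}^n\E\Big[\pi\Big(\frac{D_k}{2\rho}\Big)\prod_iD_i^{-\xi}\Big].
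\]
The right side does not depend on the $r_i$. It tends to $0$ as $\rho\to0$, by Lemma \ref{L:large} and dominated convergence. With Step 2, this proves the proposition.
\end{proof}

\section{Minkowski contents of the clusters: proof of Theorem \ref{T:minkowski}}\label{S:minkowski}

For a fixed loop $\Gamma$, let $\Cc(\Gamma)$ be its cluster in $\Lc\cup\{\Gamma\}$. We first treat this cluster, and then pass to the clusters of $\Lc$ through the Mecke formula.

\begin{lemma}\label{L:rooted}
For $\mu$-almost every $\Gamma$, there is a random Radon measure $m_{\Cc(\Gamma)}$ without atoms such that, for all $f\in C_c(\R^3)$,
\[
m_{\Cc(\Gamma),r}(f)\xrightarrow[r\to0]{L^1}m_{\Cc(\Gamma)}(f),\qquad \E\,m_{\Cc(\Gamma)}(f)=\int f(x)\,G(x,\Gamma)\,\dd x .
\]
\end{lemma}

\begin{proof}
Write $m_r=m_{\Cc(\Gamma),r}$. By \eqref{E:upper_pi},
\begin{equation}\label{E:first}
\E\,m_r(\dd x)\le C_0\dist(x,\Gamma)^{-\xi}\,\dd x\qquad\text{for all }r>0 .
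\end{equation}
By \eqref{E:one_loop}, the loops of diameter larger than $\eta$ that pass within a small distance $t$ of $x$ have measure at most $C(\eta)t$. Since $\xi<1$, Fubini's theorem shows that the density in \eqref{E:first} is locally integrable for $\mu$-almost every $\Gamma$. Fix such a loop.

Suppose first that the support of $f$ avoids $\Gamma$. Then
\[
\E[m_r(f)m_{r'}(f)]=\iint f(x)f(y)\,(rr')^{-\xi}\,\P\big(\Cc(\Gamma)\text{ meets }B(x,r)\text{ and }B(y,r')\big)\,\dd x\,\dd y .
\]
By Proposition \ref{P:limit}, the integrand converges for $x\ne y$ as $r,r'\to0$. By Lemma \ref{L:arms}, it is bounded by $C(f,\Gamma)|x-y|^{-2\xi}$, which is locally integrable. Hence the left side converges as $r,r'\to0$, which means that $m_r(f)$ is Cauchy in $L^2$.

By \eqref{E:first}, small neighbourhoods of $\Gamma$ have small expected mass, uniformly in $r$. So $m_r(f)$ converges in $L^1$ for every $f\in C_c(\R^3)$. The limits define a random Radon measure $m$ with $m(\Gamma)=0$, whose mean is given by Theorem \ref{T:one_point}. Away from $\Gamma$, the measure $\E[m\otimes m]$ is locally bounded by $C|x-y|^{-2\xi}\dd x\,\dd y$. It therefore does not charge the diagonal, and $m$ has no atoms.
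\end{proof}

\begin{proof}[Proof of Theorem \ref{T:minkowski}]
\textbf{Step 1: convergence.} Let $\mathsf A$ be a set of loops of finite measure, and let $f\in C_c(\R^3)$. By the Mecke formula, Lemma \ref{L:rooted} and dominated convergence,
\[
\E\sum_{\ell\in\Lc\cap\mathsf A}1\wedge\big|m_{\Cc(\ell),r}(f)-m_{\Cc(\ell),r'}(f)\big|\xrightarrow[r,r'\to0]{}0 .
\]
If $\mathsf A$ is large, then $\Cc_k$ contains a loop of $\mathsf A$ with probability close to one. Since $\Cc_k$ is bounded, $m_{\Cc_k,r}$ converges weakly in probability to a finite measure. This measure has no atoms by Lemma \ref{L:rooted}, and it is carried by $\overline{\Cc_k}$.

\textbf{Step 2: covariance.} Step 1 also applies to the soup $\phi(\Lc)$, and almost surely $\phi^{-1}(\infty)\notin\overline{\Cc_k}$. Let $\eta>0$ be small, and let $f\ge0$ be supported in a small ball on which $|\phi'|/\lambda\in[1-\eta,1+\eta]$ for some $\lambda>0$. For $x$ in this ball and $r$ small,
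\[
B\big(\phi(x),(1-2\eta)\lambda r\big)\subset\phi(B(x,r))\subset B\big(\phi(x),(1+2\eta)\lambda r\big).
\]
Change variables and let $r\to0$. We find that $m_{\phi(\Cc_k)}(f\circ\phi^{-1})$ lies within a factor $1+O(\eta)$ of $\lambda^{3-\xi}m_{\Cc_k}(f)$. A partition of unity gives \eqref{E:cov_measure}.

\textbf{Step 3: support.} Let $Y$ be the union of the clusters whose content is nonzero. By Lemma \ref{L:rooted}, \ref{B2} and the positivity of $G$, the set $Y$ is nonempty with positive probability. It then contains a loop.

Let $W$ be an independent Brownian motion started at $0$. By \ref{B2}, it hits $Y$ with positive probability. By scaling, the probability that it does so during $(0,t]$ does not depend on $t$. Hence, with positive probability, $W$ hits $Y$ at arbitrarily small times. This event is invariant under simultaneous scaling of $\Lc$ and $W$. Scaling by a fixed factor is mixing on $\Lc$ and ergodic on $W$, hence ergodic on the pair. So the event has probability one. Since $\pi(R)\to0$, the diameters of the clusters hit at small times tend to $0$.

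We now use translation invariance, the absolute continuity of a bridge with respect to Brownian motion on short time intervals, and the invariance of $\mu$ under rerooting. They show that the following holds almost surely, for $\mu$-almost every $\Gamma$ and almost every time $s$. The loop $\Gamma$ meets clusters of $\Lc$ with nonzero content that lie in arbitrarily small neighbourhoods of $\Gamma(s)$.

These clusters are contained in $\Cc(\Gamma)$, and the content is monotone under inclusion. Hence $\Gamma$ lies in the support of $m_{\Cc(\Gamma)}$. By the Mecke formula, almost surely every loop of $\Lc$ lies in the support of the content of its cluster.
\end{proof}

\section{Construction of \texorpdfstring{$h_\theta$}{h theta}: proof of Theorem \ref{T:field}}\label{S:field}

We need two lemmas. The first identifies the covariance, and the second produces clusters of large mass.

\begin{lemma}\label{L:covariance}
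As measures on $\R^3\times\R^3$, we have $\E\sum_k m_{\Cc_k}\otimes m_{\Cc_k}=\tau_2(x,y)\,\dd x\,\dd y$.
\end{lemma}

\begin{lemma}\label{L:mass}
Let $\mathsf A_N$ be the set of loops that make exactly $N$ round trips between $S(1)$ and $S(2)$. There exist $c,C>0$ such that for all $N\ge1$,
\[
c^N\le\mu(\mathsf A_N)\le C\qquad\text{and}\qquad\int_{\mathsf A_N}\E\,m_{\Cc(\Gamma)}(B(1/2))\,\mu(\dd\Gamma)\ge cN^\xi\mu(\mathsf A_N).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:field}]
It is enough to consider $s\in(\xi,3/2)$. Let $\psi\in C_c^\infty(\R^3)$. The squared $H^{-s}$ norm of a measure is its energy for a Bessel kernel, which is bounded by $C|x-y|^{2s-3}$. By Lemma \ref{L:covariance},
\[
\E\sum_k\|\psi m_{\Cc_k}\|_{H^{-s}}^2\le C\iint|\psi(x)\psi(y)|\,|x-y|^{2s-3-2\xi}\,\dd x\,\dd y<\infty .
\]
The partial sums of $\sum_k\sigma_k\psi m_{\Cc_k}$ thus form an $L^2$-bounded martingale in a Hilbert space. They converge almost surely and in $L^2$. As the terms are orthogonal, the limit does not depend on the order of summation.

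Point 1 follows from Lemma \ref{L:covariance} and Theorem \ref{T:n_point}. For Point 2, let $\tilde h$ be the field built from $\phi(\Lc)$, where $\phi(\Cc_k)$ receives the sign $\sigma_k$. It has the same law as $h_\theta$. By \eqref{E:cov_measure}, $(\tilde h,f)=(h_\theta,|\phi'|^{3-\xi}f\circ\phi)$ for every test function $f$ supported away from $\phi(\infty)$. Equivalently, $|\phi'|^\xi\,\tilde h\circ\phi=h_\theta$.

For Point 3, we may apply a similarity and multiply $f$ by a constant, so that $f\ge1$ on $B(1/2)$. Let $Z=\sup_km_{\Cc_k}(f)$. By the conditional Jensen inequality,
\[
\E[(h_\theta,f)^{2N}\mid\Lc]\ge\Big(\sum_km_{\Cc_k}(f)^2\Big)^N\ge Z^{2N}.
\]
On the other hand, the Mecke formula, Jensen's inequality and Lemma \ref{L:mass} give
\[
\E\big[\#(\Lc\cap\mathsf A_N)\,Z^N\big]\ge\theta\int_{\mathsf A_N}\E\big[m_{\Cc(\Gamma)}(f)^N\big]\,\mu(\dd\Gamma)\ge\theta c^N(cN^\xi)^N .
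\]
By the Cauchy--Schwarz inequality, the left side is at most $C\,\E[Z^{2N}]^{1/2}$. Hence $\|(h_\theta,f)\|_{L^{2N}}\ge cN^\xi$. The $L^p$ norms of a Gaussian variable grow like $p^{1/2}$, so $h_\theta$ is not Gaussian when $\xi>1/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:covariance}]
The contents have no atoms, so neither side charges the diagonal. It is therefore enough to test against $f\otimes g$, where $f,g\in C_c(\R^3)$ are nonnegative and have supports at distance $\eta>0$. Let $r<\eta/4$, and let $\nu_r(x,y)$ be the number of clusters that meet both $B(x,r)$ and $B(y,r)$. Set
\[
Y_r:=\sum_km_{\Cc_k,r}(f)\,m_{\Cc_k,r}(g)=r^{-2\xi}\iint f(x)g(y)\,\nu_r(x,y)\,\dd x\,\dd y .
\]
Define $Y_r'$ by the same integral with $\nu_r$ replaced by $\one_{\{\nu_r\ge1\}}$.

Only clusters of diameter at least $\eta/2$ that meet a fixed compact set contribute to $Y_r$. Each of them crosses one of finitely many fixed shells of ratio $R_0$. By the BK inequality and Assumption \ref{A:main}, there are almost surely finitely many of them. So Theorem \ref{T:minkowski} gives $Y_r\to\sum_km_{\Cc_k}(f)m_{\Cc_k}(g)$ in probability.

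By the BK inequality and Lemma \ref{L:arms}, $\P(\nu_r\ge k)\le(Cr^{2\xi})^k$ on the supports. Hence $\E|Y_r-Y_r'|\to0$. By Theorem \ref{T:n_point} and dominated convergence, $\E Y_r'\to\iint f(x)g(y)\tau_2(x,y)\,\dd x\,\dd y$.

Finally, apply Lemma \ref{L:arms} to four points $x,x',y,y'$, with $d_i=(|x-x'|\wedge\eta)/10$ for the first two and $d_i=(|y-y'|\wedge\eta)/10$ for the last two. This gives
\[
\E[(Y_r')^2]\le C\iint\frac{f(x)f(x')\,\dd x\,\dd x'}{(|x-x'|\wedge\eta)^{2\xi}}\iint\frac{g(y)g(y')\,\dd y\,\dd y'}{(|y-y'|\wedge\eta)^{2\xi}}<\infty .
\]
So $(Y_r')$ is uniformly integrable, and the expectations converge to the expectation of the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:mass}]
The bounds on $\mu(\mathsf A_N)$ follow from \eqref{E:decomp}. Sample $\Gamma$ from $\mu$ restricted to $\mathsf A_N$ and normalised. Given their endpoints, its $N$ inner pieces are independent.

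Fix $x\in B(1/2)$, and let $t=1/(8N)$. Brownian motion started on $S(1)$ hits $S(x,3t/2)$ before $S(2)$ with probability at least $ct$. By \ref{B2} and scaling, with probability at least $1/2$ it then traces an arc of capacity at least $ct$ before leaving the shell $\{t\le|z-x|\le2t\}$. From there, its exit density on $S(2)$ is bounded below.

Hence each inner piece, given its endpoints, contains such an arc with probability at least $c/N$. With probability at least $c$, one of the $N$ pieces does. On that event, \eqref{E:G_lower} gives $G(x,\Gamma)\ge cN^\xi$. We conclude by integrating over $x\in B(1/2)$ and using Lemma \ref{L:rooted}.
\end{proof}

\end{document}
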